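\documentclass{amsart}
\usepackage{amsfonts,amsthm,amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Positive scalar curvature on ruled surfaces]{Exotic diffeomorphisms and positive scalar curvature on ruled surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the space of positive scalar curvature metrics on $S^2 \times \Sigma$ is disconnected for every closed oriented surface $\Sigma$ of positive genus. To our knowledge these are the first symplectic $4$-manifolds with this property. We also show that $S^2 \times \Sigma$ has an exotic diffeomorphism, and that it has two symplectic forms which agree outside a ball but are not joined by a path of symplectic forms. The first two results extend to a large class of $4$-manifolds which is closed under connected sum. The proofs use a mod $2$ invariant of one-parameter families, extracted from the $\mathbb{Z}_4$-equivariant Real Bauer--Furuta map, together with the exotic diffeomorphism of $S^4$ found by Kang, Park and Taniguchi.
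\end{abstract}

\maketitle

\section{Introduction}

Gauge theory for one-parameter families can separate path components of the diffeomorphism group of a $4$-manifold $X$, and of the space $\mathcal{R}^+(X)$ of metrics of positive scalar curvature. Call a diffeomorphism {\em exotic} if it is isotopic to the identity topologically but not smoothly. Ruberman constructed the first exotic diffeomorphisms \cite{ru1} and the first simply connected $4$-manifolds with $\mathcal{R}^+(X)$ disconnected \cite{ru2}. Many examples have followed, including manifolds with odd $b_+$ \cite{bar2} and aspherical manifolds \cite{klmm}. Recently Kang, Park and Taniguchi \cite{kpt} found an exotic diffeomorphism of $S^4$ supported in a ball. They showed that it remains exotic in every $\mathbb{Z}_2$-homology $4$-sphere and every homotopy $K3$ surface, and that $\mathcal{R}^+(S^4)$ is disconnected.

These results leave open whether $\mathcal{R}^+(X)$ can be disconnected when $X$ is a K\"ahler surface, or more generally a symplectic $4$-manifold. By \cite{liu,oo}, a closed symplectic $4$-manifold with a metric of positive scalar curvature is rational or ruled. Thus $b_+ = 1$ and $b_1$ is even. The one-parameter Seiberg--Witten moduli spaces then have odd dimension, so the count of points used in \cite{ru2} is unavailable. In this paper we answer the question by passing to a double cover and working with the Real Seiberg--Witten equations, for which the effective value of $b_+$ is zero.

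\subsection{Ruled surfaces and neutral pairs}

\begin{theorem}\label{thm:ruled}
Let $\Sigma$ be a closed, connected, oriented surface of positive genus, let $X = S^2 \times \Sigma$ and let $\omega$ be a product symplectic form on $X$. There is a diffeomorphism $f$ of $X$, supported in a Darboux ball, with the following properties.
\begin{itemize}
\item[(1)]{$f$ is exotic.}
\item[(2)]{For every $g \in \mathcal{R}^+(X)$, the metrics $g$ and $f^*g$ lie in different path components of $\mathcal{R}^+(X)$. In particular $\mathcal{R}^+(X)$ is disconnected.}
\item[(3)]{No path of symplectic forms joins $\omega$ to $f^*\omega$.}
\end{itemize}
\end{theorem}

Lin, Wu, Xie and Zhang \cite{lwxz} have already found non-isotopic cohomologous symplectic forms on irrational ruled surfaces, using the Dax invariant. The point of (3) is that the two forms differ only inside a ball. The corresponding statement for the ball itself is proved in \cite{kpt}.

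Parts (1) and (2) are cases of a more general theorem. For $w \in H^1(X ; \mathbb{Z}_2)$, let $\mathbb{R}_w$ be the associated real local system.

\begin{definition}\label{def:neutral}
Let $X$ be a closed, connected, oriented, smooth $4$-manifold and let $w \in H^1(X ; \mathbb{Z}_2)$ be non-zero. The pair $(X,w)$ is {\em neutral} if
\begin{itemize}
\item[(1)]{$w_2(X) = w^2$, and}
\item[(2)]{$H^2(X ; \mathbb{R}_w) = 0$.}
\end{itemize}
\end{definition}

\begin{theorem}\label{thm:main}
Let $(X_1,w_1), \dots , (X_m , w_m)$ be neutral pairs, $m \ge 1$, and let $X = X_1 \# \cdots \# X_m$. Then every smoothly embedded $4$-ball in $X$ supports an exotic diffeomorphism $f$ of $X$ which fixes no path component of $\mathcal{R}^+(X)$. Hence $\mathcal{R}^+(X)$ is empty or disconnected.
\end{theorem}

For instance, $\mathcal{R}^+(X)$ is disconnected for a connected sum of any number of copies of $S^2 \times T^2$. Our method needs a double cover satisfying Definition \ref{def:neutral}. It gives no information about the non-trivial $S^2$-bundle over $\Sigma$, or about $S^2 \times S^2$ and $\mathbb{CP}^2$, for which the existence of exotic diffeomorphisms is asked in \cite{kpt}.

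\subsection{A Real families invariant}

The Real Seiberg--Witten equations are due to Tian and Wang \cite{tw}. For free involutions they are the $Pin^-(2)$-monopole equations of Nakamura \cite{na1,na2}, who already exploited the vanishing of twisted cohomology on $S^2 \times \Sigma$ to study exotic smooth structures. The degree of the Real Bauer--Furuta map was introduced by Miyazawa \cite{mi}. We use this map in the form described by Baraglia \cite[\S\S 5, 7]{bar}, which allows a non-trivial Real Jacobian and retains a $\mathbb{Z}_4$-symmetry in the spin case. See also \cite{kato,wu}.

A neutral pair carries a {\em twisted spin structure} (Section \ref{sec:twisted}). To a diffeomorphism $f$ of $X$ with a lift to this structure we assign a number $\nu(E_f) \in \mathbb{Z}_2$, where $E_f$ is the mapping torus. It has three properties.

\noindent {\bf 1. Isotopy.} If $f$ is smoothly isotopic to the identity, then $\nu(E_f) = 0$ for every choice of lift.

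\noindent {\bf 2. Positive scalar curvature.} If $E_f$ has a fibrewise metric of positive scalar curvature, then $\nu(E_f) = 0$.

\noindent {\bf 3. Connected sums.} If $f$ is supported in a ball, then the families Real Bauer--Furuta class of $E_f$ is the product of the class of $X$ with the ordinary families class of the corresponding diffeomorphism of $S^4$.

The diffeomorphism of Kang--Park--Taniguchi is detected by a $Pin(2)$-equivariant stable homotopy class $\alpha$, identified by Lin and Mukherjee \cite{lm}. Multiplying $\alpha$ by the invariant of the ambient manifold is also the strategy used for $K3$ in \cite{kpt}. The difficulty here is that only $\mathbb{Z}_4 \subset Pin(2)$ acts. The Dirac index is then complex rather than quaternionic, so it has no preferred trivialisation over a circle. We show that $\alpha$ survives both the restriction to $\mathbb{Z}_4$ and the resulting indeterminacy.

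\subsection{Structure of the paper}

Section \ref{sec:twisted} sets up the monopole map of a twisted spin structure. Section \ref{sec:stems} contains the computations in equivariant stable homotopy. In Section \ref{sec:inv} we define $\nu$ and prove its two vanishing properties. The connected sum formula is proved in Section \ref{sec:csf}, and Section \ref{sec:app} contains the proofs of Theorems \ref{thm:main} and \ref{thm:ruled}.

\section{Twisted spin structures}\label{sec:twisted}

Throughout, $Pin(2) = S^1 \cup jS^1 \subset \mathbb{H}$ and $G = \langle j \rangle \cong \mathbb{Z}_4$. We write $\mathbb{C}$ for the representation of $G$ on which $j$ acts as $i$.

Let $(X,w)$ be neutral and let $\widetilde{X} \to X$ be the double cover determined by $w$. A {\em twisted spin structure} is a principal $Spin(4) \times_{\pm 1} G$-bundle $P \to X$ which lifts the $SO(4) \times \mathbb{Z}_2$-bundle formed by the frame bundle and $\widetilde{X}$. The obstruction to such a lift is $w_2(X) + w^2$, so one exists, and we fix it. Replacing $Spin(4)$ by the double cover of $GL^+(4,\mathbb{R})$ makes the notion independent of the metric. Note that $P$ is a principal $G$-bundle over the frame bundle. Hence isotopies of $X$ lift to $P$, and the automorphisms of $P$ covering the identity on frames are exactly the elements of $G$.

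On a spin $4$-manifold the Seiberg--Witten equations are local and $Pin(2)$-equivariant, with $j$ acting on imaginary forms as $-1$. They can therefore be twisted by $G$. The spinor bundles $S^{\pm}$ are associated to $P$ through the action $(s,z) \cdot \psi = s_{\pm} \psi z^{-1}$ on $\mathbb{H}$, and forms take values in $i\mathbb{R}_w$. Since $G$ is abelian, it still acts: $j$ is a complex structure on $S^{\pm}$ and is $-1$ on forms. On $\widetilde{X}$, these are the Real Seiberg--Witten equations for the spin structure $P \to \widetilde{X}$ and the covering involution.

Fix $k \ge 4$, and an $L^2$-bounded linear map $pr$ from twisted $1$-forms to $H^1(X ; i\mathbb{R}_w)$ which sends each closed form to its class. Such maps form a convex set. For $\psi \in L^2_k(S^+)$ and $a \in L^2_k(T^*X \otimes i\mathbb{R}_w)$, put
\[
\ell(\psi,a) = (D\psi ,\, d^*a ,\, d^+a ,\, pr(a)), \qquad c(\psi,a) = (a \cdot \psi ,\, 0 ,\, -q(\psi) ,\, 0),
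\]
where $D$ is the Dirac operator and $q$ is the usual quadratic map. The {\em monopole map} is $\mu = \ell + c$, with values in the corresponding $L^2_{k-1}$ space. It is $G$-equivariant and $c$ is compact. It is the Real monopole map over the trivial point of the Real Jacobian. Write $\ell_0 = (d^*,d^+,pr)$.

\begin{lemma}\label{lem:basic}
Let $(X,w)$ be neutral.
\begin{itemize}
\item[(1)]{$\ell_0$ is an isomorphism, and $D$ is complex linear of index zero.}
\item[(2)]{$\mu^{-1}(0)$ is bounded, uniformly in compact families of metrics and maps $pr$.}
\item[(3)]{If the metric has positive scalar curvature, then $D$ is invertible and $\mu^{-1}(0) = \{0\}$.}
\end{itemize}
\end{lemma}
\begin{proof}
The groups $H^0(X ; \mathbb{R}_w)$ and $H^2(X ; \mathbb{R}_w)$ vanish, so Hodge theory shows that $\ell_0$ is an isomorphism. Since $H^2(\widetilde{X} ; \mathbb{R}) = H^2(X ; \mathbb{R})$, the signatures satisfy $\sigma(X) = \sigma(\widetilde{X}) = 2\sigma(X)$. So the real index $-\sigma(X)/4$ of $D$ is zero.

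At a zero of $\mu$, the Weitzenb\"ock formula gives
\begin{equation}\label{equ:weitz}
d^*d|\psi|^2 + \tfrac{1}{2} \mathrm{scal} \, |\psi|^2 + C|\psi|^4 \le 0
\end{equation}
for a universal constant $C > 0$. The maximum principle bounds $\psi$ in $C^0$. Then $\ell_0 a = (0,q(\psi),0)$ bounds $a$ in $L^p_1$ for every $p$, and bootstrapping gives (2). If $\mathrm{scal} > 0$, then (\ref{equ:weitz}) gives $\psi = 0$, hence $a = 0$. In this case $D$ is invertible by the Lichnerowicz formula.
\end{proof}

\section{Equivariant stable stems}\label{sec:stems}

For $r = 0,1$, let $K_r$ be the kernel of the map $\pi_r^G(S^0) \to \pi_r^{G/\{\pm 1\}}(S^0)$ which takes fixed points of $\{ \pm 1\}$. By the tom Dieck splitting \cite{die},
\[
K_r \cong \pi_r^G(EG_+) \cong \pi_r^s(BG_+).
\]
This is the bordism group of closed $r$-manifolds with a free $G$-action and an invariant stable framing. Thus $K_0$ is infinite cyclic, generated by $[G]$, and
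\[
K_1 \cong \mathbb{Z}_2 \oplus \mathbb{Z}_4.
\]
The class of a $1$-manifold $M$ is the pair $(\epsilon,h)$, where $\epsilon \in \pi_1^s \cong \mathbb{Z}_2$ is the framed bordism class of $M/G$ and $h \in \mathbb{Z}_4$ is the total holonomy of $M \to M/G$. Recall that a circle with its rotation invariant framing represents the generator $\eta$ of $\pi_1^s$.

The stable cohomotopy ring of the circle, with trivial action, is
\[
\pi^0_G(S^1) = \pi_0^G(S^0) \oplus \pi_1^G(S^0).
\]
The first component is restriction to a point. The second summand is the kernel of this restriction, and has square zero. We use the same notation for other groups. Define $J \in K_1$ by requiring that $1+J$ is the class of the loop of rotations $t \mapsto e^{2\pi i t}$ of the sphere $S^{\mathbb{C}}$.

Lin and Mukherjee \cite{lm} (see also \cite[\S 2]{kpt}) proved that the kernel of the $S^1$-fixed point map
\[
\pi_1^{Pin(2)}(S^0) \to \pi_1^{\mathbb{Z}_2}(S^0)
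\]
has order two, in the universe generated by the trivial representation, the sign representation and $\mathbb{H}$. Let $\alpha$ be its generator, and let $res$ denote restriction from $Pin(2)$ to $G$.

\begin{lemma}\label{lem:stems}
In $K_1$ we have:
\begin{itemize}
\item[(1)]{$[G] \cdot (\epsilon,h) = (h \bmod 2 ,\, 0)$.}
\item[(2)]{$J = (1 , \pm 1)$.}
\item[(3)]{$res(\alpha) = (1,2)$.}
\end{itemize}
\end{lemma}
\begin{proof}
(1) The class $(1,0)$ is represented by four invariantly framed circles, so its underlying non-equivariant class is $4\eta = 0$. The class $(1,1)$ is represented by one invariantly framed circle, on which $G$ acts by rotations, so its underlying class is $\eta$. These two elements generate $K_1$. Hence the underlying class of $(\epsilon,h)$ is $h\eta$. If $M$ represents $(\epsilon,h)$, then $[G] \cdot (\epsilon,h)$ is represented by $G \times M$, which is a trivial covering of $M$. This gives (1).

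(2) The loop of rotations is $S^1$-equivariant and is the identity on the fixed set, off which $S^1$ acts freely. So $J$ is the restriction of an element of
\[
\pi_1^{S^1}(ES^1_+) \cong \pi_1^s( \Sigma \mathbb{CP}^\infty_+) \cong \mathbb{Z}.
\]
This group is generated by the invariantly framed free orbit, which restricts to $(1,1)$. The underlying class of $J$ is $\eta$, so $J$ is an odd multiple of $(1,1)$.

(3) Let $Pin(2)$ act on itself by left translation, and give it a left invariant framing. The action is free, so the resulting class in $\pi_1^{Pin(2)}(S^0)$ lies in the kernel of the $S^1$-fixed point map. The quotient $G \backslash Pin(2)$ is the circle $S^1/\{\pm 1\}$ with an invariant framing. Its holonomy is $-1 = j^2$. So this class restricts to $(1,2)$. In particular it is non-zero, and therefore equals $\alpha$.
\end{proof}

\section{The families invariant}\label{sec:inv}

\subsection{Definition}

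Let $(X,w)$ be neutral. Let $E \to S^1$ be a smooth bundle with fibre $X$, with a fibrewise twisted spin structure restricting to $P$. After choosing a fibrewise metric and a fibrewise map $pr$, we obtain a family of monopole maps. By Lemma \ref{lem:basic}, all of their zeros lie inside a ball bundle of some radius $R$. We apply the finite-dimensional approximation of \cite{bf} to this ball bundle. As in \cite{b2}, the result is unchanged by equivariant homotopies, through compact perturbations of Fredholm operators, which have no zeros on the bounding sphere bundle. Indeed, such maps are proper on closed bounded sets, so they are bounded away from zero on the sphere bundle.

We identify the form parts of the domain and target by means of $\ell_0$. The index of $D$ is a complex virtual bundle of rank zero over $S^1$. It has a stable complex trivialisation $\theta$, and the homotopy classes of these form a torsor over $\pi_1(U) \cong \mathbb{Z}$. Given $\theta$, the approximation is a fibrewise self-map of a sphere bundle. It restricts to the identity on the fixed set of $\{\pm 1\}$, where $\psi = 0$. So it defines a class
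\[
BF(E,\theta) = \Phi + x \in \pi^0_G(S^1), \qquad \Phi = 1 + n[G], \quad x \in K_1.
\]
Here $\Phi = \Phi(X)$ is the invariant of the fibre. Up to sign, the odd integer $1+4n$ is the Real degree of \cite{mi,bar}.

\begin{definition}
If $x = (\epsilon,h)$, put $\nu(E) = \epsilon + (1+n)h \in \mathbb{Z}_2$.
\end{definition}

\begin{proposition}
The number $\nu(E)$ depends only on the isomorphism class of $E$ with its fibrewise twisted spin structure.
\end{proposition}
\begin{proof}
The metric and $pr$ vary in convex sets, so by Lemma \ref{lem:basic} only $\theta$ needs to be considered. Changing $\theta$ by a generator of $\pi_1(U)$ multiplies $BF(E,\theta)$ by $1 \pm J$. This adds $\pm \Phi J$ to $x$. By Lemma \ref{lem:stems}, $\Phi J = (1+n , \pm 1)$, which lies in the kernel of $(\epsilon,h) \mapsto \epsilon + (1+n)h$.
\end{proof}

Given a diffeomorphism $f$ with a lift to $P$, let $E_f = X \times [0,1]/(p,1) \sim (f(p),0)$ be the mapping torus, with the induced fibrewise structure.

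\subsection{Isotopy}

\begin{proposition}\label{prop:isotopy}
If $f$ is smoothly isotopic to the identity, then $\nu(E_f) = 0$ for every lift of $f$.
\end{proposition}
\begin{proof}
Lifting the isotopy to $P$, we may assume that $f$ is the identity and that its lift is an element $z = j^r \in G$. Take a constant metric and $pr$, and a constant complex isomorphism $ker(D) \cong coker(D)$. These commute with $z$. Then $BF(E_f,\theta)$ is the mapping torus of the $G$-map $\Phi$, formed using the action of $z^{\pm 1}$ on its domain and target.

Forming this mapping torus is an additive map $\pi_0^G(S^0) \to \pi^0_G(S^1)$ which sends $1$ to $1$. It sends $[G]$ to the transfer of the principal $G$-bundle over $S^1$ with holonomy $z^{\pm 1}$. Under the identification of $K_0 \oplus K_1$ with the group of stable maps $S^1_+ \to BG_+$, this transfer is the classifying map of the bundle. Its composition with $BG_+ \to S^0$ is the constant class $1$, so it equals $[G] + (0,\pm r)$. Hence $x = (0 , \pm nr)$ and $\nu(E_f) = (1+n)nr = 0$.
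\end{proof}

\subsection{Positive scalar curvature}

\begin{proposition}\label{prop:psc}
If $E$ has a fibrewise metric of positive scalar curvature, then $\nu(E) = 0$.
\end{proposition}
\begin{proof}
By Lemma \ref{lem:basic} (3), $D$ is fibrewise invertible and so defines a trivialisation $\theta$. Consider $\ell + sc$ for $0 \le s \le 1$. If $s > 0$ and $y$ is a zero of this map, then $sy$ is a zero of $\mu$, so $y = 0$. For $s=0$ the map is a linear isomorphism. Hence $BF(E,\theta) = 1$.
\end{proof}

\section{Connected sum formula}\label{sec:csf}

Let $\varphi$ be a diffeomorphism of $D^4$ which is the identity near the boundary. Choose orientation preserving embeddings of $D^4$ in $X$ and in $S^4$, and extend $\varphi$ by the identity. Lift these extensions to the twisted spin structure of $X$ and the spin structure of $S^4$ so that the lifts are the identity outside the ball. Denote the mapping tori by $E_\varphi$ and $E^0_\varphi$. The spin family $E^0_\varphi$ has an ordinary families Bauer--Furuta class
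\[
BF(E^0_\varphi) \in \pi^0_{Pin(2)}(S^1).
\]
It is defined as above, using the quaternionic trivialisation of the Dirac index, which is unique up to homotopy.

\begin{theorem}\label{thm:glue}
Let $(X,w)$ be neutral. For a suitable trivialisation $\theta$,
\[
BF(E_\varphi , \theta) = \Phi(X) \cdot res \, BF(E^0_\varphi).
\]
\end{theorem}

The argument is Bauer's method of permuting necks \cite{b2}. Versions for Real structures and for families appear in \cite[\S 9]{bar} and \cite{tom}. Since we need both at once, we give the proof.

\subsection{Permuting the necks}

Let $M_1^-$ be $X$ with the open ball removed. Let $M_2^-, M_3^-, M_1^+, M_3^+$ be copies of $D^4$. Let $M_2^+$ be the family of discs over $S^1$ with monodromy $\varphi$. We call these six pieces {\em cores}. Give them metrics which are products with the unit $3$-sphere near the boundary. Only $M_2^+$ depends on $t \in S^1$. With $N = [-L,L] \times S^3$ and indices modulo $3$, put
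\[
Z_L = \bigsqcup_i M_i^- \cup N \cup M_i^+, \qquad Z'_L = \bigsqcup_i M_i^- \cup N \cup M_{i+1}^+.
\]
Then $Z_L$ is the disjoint union of $E^0_\varphi$ with constant families $X$ and $S^4$, while $Z'_L$ is the disjoint union of $E_\varphi$ with two constant families $S^4$. Let $Z_\infty$ be the disjoint union of the cores with half-infinite cylinders attached.

Reduce $P$ to a spin structure over the ball, so that the equations are untwisted away from $M_1^-$. Define $pr$ by pairing with fixed closed twisted $3$-forms, supported in $M_1^-$, which represent a basis of $H^3(X ; \mathbb{R}_w)$. On each spherical component we use the ordinary monopole map, with its symmetry restricted to $G$. There $d^*$ has a one-dimensional cokernel. We remove it by adding a variable $u_i \in i\mathbb{R}$ and replacing $d^*a$ by $d^*a + u_i\chi_i$, for $i = 2,3$, where $\chi_i$ is a function of integral $1$ supported in $M_i^-$. This only suspends the map.

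Let $\mu = \ell + c$ and $\mu' = \ell' + c'$ be the resulting maps on $Z_L$ and $Z'_L$. The class of a disjoint union is the product of the classes, and the round sphere has class $1$. So the classes of $\mu$ and $\mu'$ are the two sides of Theorem \ref{thm:glue}.

Regard sections over the three necks as triples of sections over $N$, and let $r$ be the coordinate on $[-L,L]$. A cyclic permutation of three letters is even. So there is a smooth function $V$ of $r/L$, with values in $SO(3)$, which is the identity for $r \le -L/2$ and the appropriate permutation matrix for $r \ge L/2$. It defines a $G$-equivariant isomorphism from sections on $Z_L$ to sections on $Z'_L$. We have
\[
V^{-1} \ell' V = \ell + K,
\]
where $K$ is the zeroth order operator obtained by tensoring the symbol of $\ell$ at $dr$ with $V^{-1} \partial_r V$. The coefficients of $K$ and their derivatives are $O(1/L)$.

Let $\beta$ be a smooth function of $r/L$, with values in $[0,1]$, equal to $1$ for $|r| \le L/2$ and to $0$ for $|r| \ge 3L/4$. For $0 \le s \le 1$ consider the maps
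\begin{equation}\label{equ:homotopy}
\begin{gathered}
\ell + (1-s\beta)c, \qquad \ell + sK + (1-\beta)c, \\
\ell + K + (1-(1-s)\beta) V^{-1} c' V.
\end{gathered}
\end{equation}
Wherever $\beta \neq 1$, the matrix $V$ is a permutation matrix and $V^{-1}c'V = c$. So these three paths join up to give a $G$-equivariant homotopy from $\mu$ to $V^{-1} \mu' V$.

\subsection{Estimates}

The {\em flux} of a configuration is the triple $F(r)$ of integrals of $*a$ over the slices $\{r\} \times S^3$. Every zero of a map in (\ref{equ:homotopy}) has zero flux. Indeed, $F(L) = 0$ because $d^*a = 0$ on the discs $M_i^+$. Integrating the $d^*$-component of the equation over the slices gives a homogeneous linear ordinary differential equation for $F$, so $F \equiv 0$. Integrating over $M_i^-$ then gives $u_i = 0$ for $i=2,3$.

On $\mathbb{R} \times S^3$ the differential operator $\ell$ has the form $\partial_r + B$, with $B$ self-adjoint and elliptic. The round sphere has no harmonic spinors and no harmonic $1$-forms, so the kernel of $B$ consists of the constant multiples of $dr$. A configuration has zero flux exactly when it is orthogonal to this kernel on every slice. Hence for $1 \le l \le k$ and every $y \in L^2_l(\mathbb{R} \times S^3)$ with zero flux,
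\begin{equation}\label{equ:neck}
\| y \|_{L^2_l} \le C \| \ell y \|_{L^2_{l-1}}.
\end{equation}
Here and below, $C$ is independent of $L$, $s$ and $t$. An unlabelled norm is the $L^2_k$ norm.

\begin{lemma}\label{lem:bound}
There is a constant $R_0$ such that, for all large $L$ and all $t$, every $L^2_k$ zero of the monopole map on $Z_L$, $Z'_L$ or $Z_\infty$ with zero flux has norm at most $R_0$.
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{equ:linear}
\| a \|_{L^2} \le C \| d^+a \|_{L^2}
\end{equation}
for forms with zero flux, $d^*a = 0$ and $pr(a) = 0$, when $L$ is large or infinite. Otherwise there is a sequence of such forms, with $L \to \infty$ or $L = \infty$, satisfying $\|a\|_{L^2} = 1$ and $\|d^+a\|_{L^2} \to 0$. Apply (\ref{equ:neck}) to $a$ times a cut-off function of $r$. This shows that the $L^2$ norm of $a$ on the unit neighbourhood of the cores is bounded below. So a subsequence converges locally to a non-zero $L^2$ form $a$ on $Z_\infty$ with zero flux and $\ell_0 a = 0$.

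This form decays exponentially along the ends. By Stokes' theorem, $\|da\|_{L^2}^2 = 2\|d^+a\|^2_{L^2} = 0$. Since $pr(a) = 0$ and $H^1(M_1^- ; \mathbb{R}_w) = H^1(X ; \mathbb{R}_w)$, we have $a = dv$ for a bounded twisted function $v$. Integration by parts gives $a = 0$, a contradiction. This proves (\ref{equ:linear}).

Now let $(\psi,a)$ be a zero as in the statement. By (\ref{equ:weitz}), $|\psi| \le C$. On the necks $\mathrm{scal} = 6$, so $d^*d|\psi|^2 + 3|\psi|^2 \le 0$ there. The comparison principle gives $|\psi|^2 \le Ce^{-\rho}$, where $\rho$ is the distance to the cores. Thus $\psi$ and $q(\psi)$ are bounded in $L^2$, and so is $a$ by (\ref{equ:linear}).

Local elliptic estimates now bound $(\psi,a)$ and its derivatives pointwise. Viewing the equations as linear equations with bounded coefficients, we can bound the $L^2_k$ norm on each unit patch by a constant times the $L^2$ norm on a slightly larger patch. Summing over the patches proves the lemma.
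\end{proof}

\begin{lemma}\label{lem:sphere}
Fix $R > R_0$. For all large $L$, no map in (\ref{equ:homotopy}) has a zero of norm $R$.
\end{lemma}
\begin{proof}
Suppose that $y_m$ are zeros of norm $R$, with $L_m \to \infty$. By elliptic regularity they are locally bounded in $L^2_{k+1}$. The maps (\ref{equ:homotopy}) agree with $\mu$ within distance $L/4$ of the cores. So after passing to a subsequence, $y_m$ converges in $L^2_{k,loc}$ near the cores to a zero $y_\infty$ on $Z_\infty$ with zero flux. By Lemma \ref{lem:bound}, $\| y_\infty \| \le R_0$.

Let $\delta > 0$. We claim that there is a $T$ such that, for large $m$, the norm of $y_m$ is at most $\delta$ on every band $[r,r+1] \times S^3$ at distance at least $T$ from the cores. If not, then a subsequence of translates converges locally to a non-zero triple $y \in L^2_k(\mathbb{R} \times S^3)$ with zero flux. Since $K \to 0$ and $\beta, V$ are functions of $r/L_m$, the limit satisfies
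\[
\ell y + b \, V_0^{-1} c(V_0 y) = 0
\]
for some constants $b \in [0,1]$ and $V_0 \in SO(3)$. If $b = 0$, then $y = 0$ by (\ref{equ:neck}). If $b > 0$, each component of $bV_0 y$ is a zero of the monopole map which decays at infinity. Its spinor vanishes by (\ref{equ:weitz}) and the maximum principle, and then its form vanishes by (\ref{equ:neck}). This contradiction proves the claim.

Let $\kappa$ be a cut-off function of $r$ which vanishes within distance $T$ of the cores and equals $1$ beyond distance $T+1$. The equation for $y_m$ expresses $\ell(\kappa y_m)$ as a sum of three terms:
\begin{itemize}
\item the commutator $[\ell,\kappa]y_m$, of $L^2_{k-1}$ norm at most $C\delta$;
\item the quadratic term, of $L^2_{k-1}$ norm at most $C\delta R$, by Sobolev multiplication on each band;
\item the term involving $K$, of $L^2_{k-1}$ norm at most $CR/L_m$.
\end{itemize}
By (\ref{equ:neck}), $\|\kappa y_m\| \le C(\delta + \delta R + R/L_m)$. Within distance $T+1$ of the cores, $y_m$ converges to $y_\infty$. Letting $m \to \infty$ gives $R \le R_0 + C\delta(1+R)$. This is false for small $\delta$.
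\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:glue}]
The operators $V^{\pm 1}$ are bounded uniformly in $L$. By Lemma \ref{lem:bound}, we can choose $R > R_0$ so that for all large $L$ the open ball of radius $R$ contains every zero of $\mu$ and of $V^{-1}\mu' V$. Choose $L$ so large that Lemma \ref{lem:sphere} applies. Then the homotopy (\ref{equ:homotopy}) has no zeros on the bounding sphere bundle.

It remains to compare the identifications of domain and target. The form part of $\ell + sK$ has index zero. It is injective, since a non-zero element of its kernel could be rescaled to a zero of norm $R$ of the second map in (\ref{equ:homotopy}). So it is invertible throughout the homotopy. The spinor part is a path of families of complex Fredholm operators. Along this path, the trivialisation of the index used for $Z_L$ is carried to a complex trivialisation for $Z'_L$. As the two spheres in $Z'_L$ form constant families, this determines the required $\theta$.
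\end{proof}

\section{Exotic diffeomorphisms, metrics and symplectic forms}\label{sec:app}

We first give examples of the pairs in Definition \ref{def:neutral}.

\begin{example}\label{ex:neutral}
The following pairs are neutral.
\begin{itemize}
\item[(1)]{$X = S^2 \times \Sigma$, with $\Sigma$ of positive genus and $w$ pulled back from a non-zero class on $\Sigma$. Here $w^2 = 0 = w_2(X)$. The twisted cohomology of $\Sigma$ is concentrated in degree $1$, so that of $X$ is concentrated in odd degrees.}
\item[(2)]{$X = S^1 \times Y$, with $Y$ a closed, connected, oriented $3$-manifold and $w$ pulled back from the generator on $S^1$. Again $w^2 = 0 = w_2(X)$, and all the twisted cohomology vanishes.}
\item[(3)]{$(X_1 \# X_2 , w_1 + w_2)$, where $(X_1,w_1)$ and $(X_2,w_2)$ are neutral. By the Mayer--Vietoris sequence, second cohomology with $\mathbb{Z}_2$ or twisted real coefficients is the direct sum of the groups of the summands, and both conditions pass to the sum.}
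\end{itemize}
\end{example}

The next theorem is the result of Kang--Park--Taniguchi that we need. Their diffeomorphism is isotopic to the covering involution of the double cover of $S^4$ branched along a Cappell--Shaneson knot.

\begin{theorem}[{\cite[\S\S 1--2]{kpt}}]\label{thm:kpt}
There is a diffeomorphism $\varphi$ of $S^4$, supported in the interior of a $4$-ball, such that the $Pin(2)$-equivariant families Bauer--Furuta class of its mapping torus is $1 + \alpha$, for either spin lift.
\end{theorem}

\begin{proposition}\label{prop:one}
Let $(X,w)$ be neutral. Let $f$ be obtained by placing $\varphi$ in a $4$-ball in $X$, with the lift which is the identity outside the ball. Then $\nu(E_f) = 1$.
\end{proposition}
\begin{proof}
By Theorems \ref{thm:glue} and \ref{thm:kpt}, for some $\theta$ we have
\[
BF(E_f,\theta) = \Phi + (1 + n[G]) \, res(\alpha).
\]
By Lemma \ref{lem:stems}, $res(\alpha) = (1,2)$ and $[G] \cdot (1,2) = 0$. Hence $x = (1,2)$, and $\nu(E_f) = 1 + 2(1+n) = 1$.
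\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Example \ref{ex:neutral} (3), $X$ belongs to a neutral pair. Let $f$ be as in Proposition \ref{prop:one}. It is topologically isotopic to the identity by the Alexander trick. It is not smoothly isotopic to the identity, by Proposition \ref{prop:isotopy}. A path in $\mathcal{R}^+(X)$ from $g$ to $f^*g$ could be taken smooth and constant near its ends. It would then define a fibrewise metric of positive scalar curvature on $E_f$, which Proposition \ref{prop:psc} excludes.
\end{proof}

A product metric on $S^2 \times \Sigma$ has positive scalar curvature when the sphere is round and small. So connected sums of such manifolds have metrics of positive scalar curvature \cite{gl}, and Theorem \ref{thm:main} shows that the space of these metrics is disconnected.

\begin{proof}[Proof of Theorem \ref{thm:ruled}]
Take $f$ as in Proposition \ref{prop:one}, supported in a Darboux ball. Parts (1) and (2) follow from Example \ref{ex:neutral} (1) and the preceding proof.

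For (3), suppose that $\omega_t$ is a path of symplectic forms from $\omega$ to $f^*\omega$. Choose a smooth path $J_t$ of $\omega_t$-tame almost complex structures, constant near its ends, with $J_0$ a product structure and $J_1 = f^*J_0$. Let $A = [S^2 \times pt]$.

The image of $\pi_2(X)$ in $H_2(X ; \mathbb{Z})$ is generated by $A$. So $J_t$-holomorphic spheres of class $A$ cannot bubble or be multiply covered. They are embedded by the adjunction formula, regular by automatic transversality \cite{hls}, and pairwise disjoint by positivity of intersections. By McDuff's deformation argument \cite{mcd} (see also \cite{wen}), for every $t$ they are the fibres of a smooth fibration of $X$, and this fibration depends smoothly on $t$.

The fibration at $t=1$ is the pullback under $f$ of the fibration at $t=0$. So these fibrations make $E_f$ into a smooth oriented $S^2$-bundle over a surface bundle over $S^1$. By Smale's theorem \cite{sm}, its structure group reduces to $SO(3)$. Choose a connection, and a fibrewise metric on the surface bundle. Give the spheres round metrics of radius $\lambda$. By O'Neill's formula, the resulting metrics on the fibres of $E_f \to S^1$ have scalar curvature $2\lambda^{-2} + O(1)$ as $\lambda \to 0$, uniformly over $S^1$. For small $\lambda$ this contradicts Propositions \ref{prop:psc} and \ref{prop:one}.
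\end{proof}

\bibliographystyle{amsplain}

\begin{thebibliography}{99}
\bibitem{bar}D. Baraglia, Exotic embedded surfaces and involutions from Real Seiberg--Witten theory. {\em Internat. J. Math.} {\bf 37} (2026), no. 4, Paper No. 2650028.
\bibitem{bar2}D. Baraglia, Exotic diffeomorphisms of reducible $4$-manifolds with odd $b_+$. arXiv:2606.31295 (2026).
\bibitem{b2}S. Bauer, A stable cohomotopy refinement of Seiberg--Witten invariants. II. {\em Invent. Math.} {\bf 155} (2004), no. 1, 21--40.
\bibitem{bf}S. Bauer, M. Furuta, A stable cohomotopy refinement of Seiberg--Witten invariants. I. {\em Invent. Math.} {\bf 155} (2004), no. 1, 1--19.
\bibitem{die}T. tom Dieck, {\em Transformation groups}. De Gruyter Studies in Mathematics, {\bf 8}. Walter de Gruyter, Berlin (1987).
\bibitem{gl}M. Gromov, H. B. Lawson, The classification of simply connected manifolds of positive scalar curvature. {\em Ann. of Math.} {\bf 111} (1980), 423--434.
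\bibitem{hls}H. Hofer, V. Lizan, J.-C. Sikorav, On genericity for holomorphic curves in four-dimensional almost-complex manifolds. {\em J. Geom. Anal.} {\bf 7} (1997), 149--159.
\bibitem{kpt}S. Kang, J. Park, M. Taniguchi, Exotic diffeomorphisms and psc metrics on the $4$-sphere. arXiv:2611.37808 (2026).
\bibitem{kato}Y. Kato, Nonsmoothable actions of $\mathbb{Z}_2 \times \mathbb{Z}_2$ on spin four-manifolds. {\em Topology Appl.} {\bf 307} (2022), Paper No. 107868.
\bibitem{klmm}H. Konno, J. Lin, A. Mukherjee, J. Mu\~noz-Ech\'aniz, Exotic diffeomorphisms on closed aspherical $4$-manifolds. arXiv:2610.21083 (2026).
\bibitem{lm}J. Lin, A. Mukherjee, Family Bauer--Furuta invariant, exotic surfaces, and Smale conjecture. arXiv:2110.09686 (2021).
\bibitem{lwxz}J. Lin, W. Wu, Y. Xie, B. Zhang, Dax invariants, light bulbs, and isotopies of symplectic structures. Preprint (2025).
\bibitem{liu}A.-K. Liu, Some new applications of general wall crossing formula, Gompf's conjecture and its applications. {\em Math. Res. Lett.} {\bf 3} (1996), 569--585.
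\bibitem{mcd}D. McDuff, The structure of rational and ruled symplectic $4$-manifolds. {\em J. Amer. Math. Soc.} {\bf 3} (1990), 679--712.
\bibitem{mi}J. Miyazawa, A gauge theoretic invariant of embedded surfaces in $4$-manifolds and exotic $P^2$-knots. arXiv:2312.02041 (2023).
\bibitem{na1}N. Nakamura, $Pin^-(2)$-monopole equations and intersection forms with local coefficients of four-manifolds. {\em Math. Ann.} {\bf 357} (2013), no. 3, 915--939.
\bibitem{na2}N. Nakamura, $Pin^-(2)$-monopole invariants. {\em J. Differential Geom.} {\bf 101} (2015), no. 3, 507--549.
\bibitem{oo}H. Ohta, K. Ono, Notes on symplectic $4$-manifolds with $b_2^+ = 1$. II. {\em Internat. J. Math.} {\bf 7} (1996), 755--770.
\bibitem{ru1}D. Ruberman, An obstruction to smooth isotopy in dimension $4$. {\em Math. Res. Lett.} {\bf 5} (1998), 743--758.
\bibitem{ru2}D. Ruberman, Positive scalar curvature, diffeomorphisms and the Seiberg--Witten invariants. {\em Geom. Topol.} {\bf 5} (2001), 895--924.
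\bibitem{sm}S. Smale, Diffeomorphisms of the $2$-sphere. {\em Proc. Amer. Math. Soc.} {\bf 10} (1959), 621--626.
\bibitem{tw}G. Tian, S. Wang, Orientability and real Seiberg--Witten invariants. {\em Internat. J. Math.} {\bf 20} (2009), no. 5, 573--604.
\bibitem{tom}J. Tomlin, A general connected sum formula for the families Bauer--Furuta invariant. Preprint (2025).
\bibitem{wen}C. Wendl, {\em Holomorphic curves in low dimensions}. Lecture Notes in Mathematics, {\bf 2216}. Springer, Cham (2018).
\bibitem{wu}H. Wu, $Pin^-(2)$ Bauer--Furuta invariants. arXiv:2603.27842 (2026).
\end{thebibliography}

\end{document}
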